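# Sharp lower bounds for the number of resonances: all radial potentials, and almost every coupling constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** In odd dimension $d\ge3$, a Schrödinger operator with bounded compactly supported potential has $O(r^d)$ resonances of modulus at most $r$. We prove the matching lower bound for $-\Delta+gV$, for every nonzero real continuous compactly supported $V$ and all $g$ outside a set of Hausdorff dimension zero. For real $V$ that is merely bounded, we lose a power of $\log r$. For radial potentials we solve the problem completely: every nonzero bounded compactly supported radial potential satisfies a Weyl law.

## 1. Introduction

Let $d\ge3$ be odd and $V\in L^\infty_c(\mathbb R^d)$. The resonances of $V$ are the poles of the meromorphic continuation of $(-\Delta+V-\lambda^2)^{-1}$. Let $n_V(r)$ count those with $|\lambda|\le r$, with multiplicity. Zworski [Z3] proved that $n_V(r)=O(r^d)$. Whether this order is attained for every real $V\ne0$ is a long-standing open problem; see [CH2, §7], [DV], [Cu]. Complex potentials may have no resonances at all [C2].

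### Previous results

- **General real potentials.** For smooth $V\neq0$, Sá Barreto [SB] proved $\limsup n_V(r)/r>0$. For bounded $V\ne0$, Smith and Zworski [SZ] proved that resonances exist.
- **Potentials of one sign, bounded away from zero on a ball.** Here $n_V(r)\ge cr^{d-1}$, by Lax–Phillips [LP] and Vasy [Va]. Christiansen [C1] proved $\limsup \log n_{gV}(r)/\log r=d$ for $g$ outside a polar set.
- **Radial potentials.** Zworski [Z2] proved $n_V(r)\sim c_da^dr^d$ when $V=v(|x|)$ is real, supported in $|x|\le a$, with $v\in C^2[0,a]$ and a jump $v(a)\ne0$. Stefanov [St] identified $c_d$, and Dinh–Vu [DV] estimated the remainder.
- **Generic potentials.** Maximal growth holds for Baire-generic potentials, and for most members of a holomorphic family that contains a potential already known to have maximal growth [C1, CH1, DV, Cu]. These results do not apply to the family $gV$ for a prescribed $V$ of variable sign.

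### New results

**Theorem 1.** *Let $V\in L_c^\infty(\mathbb R^d)$ be real and nonzero. There is a set $E\subset\mathbb C$ of Hausdorff dimension zero such that the following hold for $g\notin E$ and all $r\ge r_0(g,V)$.*

*(a) Suppose that $V$ or $-V$ is bounded below by a positive constant on some ball, as is always the case for continuous $V$. Then*
$$n_{gV}(r)\ge c\,r^d,$$
*where $c>0$ depends only on $d$, the radius of that ball, and $\operatorname{diam}\operatorname{supp}V$.*

*(b) In all cases, $n_{gV}(r)\ge r^d(\log r)^{-\kappa}$ with $\kappa=\kappa(d)$. In particular $\log n_{gV}(r)/\log r\to d$.*

The conclusions hold, in particular, for almost every real $g$.

**Theorem 2.** *Let $V\in L^\infty_c(\mathbb R^d)$ be radial and nonzero, real or complex. Let $a$ be the smallest number such that $V=0$ a.e. in $|x|>a$. Then $n_V(r)\sim c_da^dr^d$, where*
$$c_d=\frac{2d}{\pi(d-2)!}\int_{\operatorname{Re}z>0}\frac{(\operatorname{Re}\eta(z))_+}{|z|^{d+2}}\,dA(z),\qquad \eta(z)=\sqrt{1+z^2}+\log\frac z{1+\sqrt{1+z^2}}.$$

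This is the Zworski–Stefanov constant. No regularity, sign or jump condition is needed, just as in Zworski's one-dimensional theorem [Z1].

The proofs also cover explicit non-radial examples, such as the indicator function of a cube.

**Proposition 3.** *Let $V\in L_c^\infty$ be even, of one sign, and bounded away from zero near the origin. Then $n_V(r)\ge cr^d$ for large $r$.*

We do not prove that $E\cap\mathbb R=\{0\}$ in general. For an arbitrary real potential at a prescribed coupling, the problem remains open.

### The method

Rozenblum [R] showed that the positive and negative parts of a compactly supported radial Toeplitz symbol cannot cancel on the logarithmic scale. He interpolates the eigenvalues by an analytic function of their index, propagates their supposed smallness by one-variable function theory, and contradicts the size of the support.

We apply this idea to the scattering determinant. For Theorem 2 the variable is the angular momentum, and his argument is applied to a nonlinear Mellin transform. For Theorem 1 the variable is the coupling constant. In part (a), smallness propagates to very large imaginary couplings, where a ball in the support becomes opaque and a known potential can be hidden inside it.

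## 2. The scattering determinant

Fix a ball $B=B(0,a)$ outside which all potentials vanish. Let $R(\lambda)$ be the continued free resolvent, compressed to $L^2(B)$. We use the following standard facts; see [DZ, Ch. 3] and [CH2, §2].

The family $R(\lambda)$ is entire and compact. For $\operatorname{Im}\lambda\ge0$,
$$\|R(\lambda)\|\le \frac C{1+|\lambda|},\qquad \|\nabla R(\lambda)\|\le C,\qquad \|R(\lambda)\|\le(\operatorname{Im}\lambda)^{-2}.\tag{2.1}$$
The nonzero resonances of a potential $W$ are the points where $I+WR(\lambda)$ is not invertible.

Put $Q(\lambda)=R(-\lambda)-R(\lambda)$. Its kernel is a constant times $\lambda^{d-2}\int_{S^{d-1}}e^{i\lambda\omega\cdot(x-y)}d\omega$. Hence its trace norm is $O(|\lambda|^{d-2})$ for real $\lambda$.

Let $Y_{\ell j}$, $1\le j\le m_\ell$, be real orthonormal spherical harmonics of degree $\ell$. Throughout,
$$\nu=\ell+\tfrac{d-2}2,\qquad m_\ell\sim\frac{2\nu^{d-2}}{(d-2)!}.$$
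In degree $\ell$, the radial kernel of $R(ik)$ is $(\rho\rho')^{1-d/2}I_\nu(k\rho_<)K_\nu(k\rho_>)$. Since $\nu$ is a half-integer, the continuation formulas for Bessel functions give
$$Q(ik)=\sum_{\ell,j}\pi\sin(\pi\nu)\,e_{\ell j}\otimes e_{\ell j},\qquad e_{\ell j}(x)=|x|^{1-d/2}I_\nu(k|x|)Y_{\ell j}(x/|x|).\tag{2.2}$$
The power series of $I_\nu$ gives
$$|I_\nu(z)|\le \frac{(|z|/2)^\nu e^{|z|}}{\Gamma(\nu+1)}\le e^{3|z|-\nu}.$$
So the degree $\ell$ part $Q_\ell$ of $Q$ has rank at most $m_\ell$, and
$$\|Q_\ell(\lambda)\|\le Ce^{C|\lambda|-\ell}.\tag{2.3}$$

Let $\operatorname{Im}\lambda\ge0$, $|\lambda|\ge1$ and $\|W\|_\infty\le c_0|\lambda|$, with $c_0$ so small that $\|WR(\lambda)\|\le\frac14$. The scattering determinant is
$$s_W(\lambda)=\det\big((I+WR(\lambda))^{-1}(I+WR(-\lambda))\big)=\det\big(I+(I+WR(\lambda))^{-1}WQ(\lambda)\big).$$
Its zeros in this region are the negatives of resonances, with multiplicity. By (2.3) and Weyl's inequality for determinants,
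$$\log|s_W(\lambda)|\le\sum_\ell m_\ell\log\big(1+Ce^{C|\lambda|-\ell}\big)\le C|\lambda|^d,\qquad C=C(d,a).\tag{2.4}$$

The next lemma shows that one large value of $s_W$ forces many resonances.

**Lemma 4.** *There are $C=C(d,a)$ and an absolute constant $\theta>0$ such that, for $r\ge r_0(W)$, $|\lambda|=r$ and $\operatorname{Im}\lambda\ge0$,*
$$\log|s_W(\lambda)|\le Cr^d\Big(\frac{n_W(4r)}{r^d}+\frac1r\Big)^\theta .$$

*Proof.* Let $\varepsilon$ be the quantity in parentheses. By (2.4) we may assume $\varepsilon\le1$. Consider $f(\zeta)=s_W(r\zeta)$ on $\{\frac14\le|\zeta|\le4,\ \operatorname{Im}\zeta\ge0\}$.

On the two real segments, $(I+WR)^{-1}WQ$ has norm $O(1/r)$ and trace norm $O(r^{d-2})$. So for large $r$, $f$ has a continuous logarithm of modulus at most $r^{d-1}$ there.

Let $\zeta_1,\dots,\zeta_m$ be the zeros of $f$, so that $m\le n_W(4r)\le r^d$. Put $\Theta(\zeta)=\prod_j(\zeta-\zeta_j)/(\zeta-\bar\zeta_j)$. By Cartan's lemma, $\prod|\zeta-\zeta_j|\ge(32e)^{-m}$ outside discs whose radii sum to at most $1/16$. Hence $|\Theta|\ge e^{-Cm}$ on two circles $|\zeta|=\rho_1\in(\frac14,\frac12)$ and $|\zeta|=\rho_2\in(2,4)$.

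On the half-annulus between these circles write $f/\Theta=\exp(r^dh)$. The maximum principle gives $|e^h|\le C$. On each real segment, $|\Theta|=1$ and $\arg\Theta$ varies by at most $2\pi m$. So on each segment there is a real constant $\alpha$ with $|e^h-e^{i\alpha}|\le C\varepsilon$.

From any point of the unit semicircle, one of the two segments has harmonic measure at least an absolute $\theta>0$. The two-constants theorem gives $|e^h|\le1+C\varepsilon^\theta$ at that point. Since $|\Theta|\le1$, the lemma follows. ∎

## 3. Propagation in the coupling constant

The following lemma is where reality of the potential is used. No sign is assumed for $W$ or $F$, and the size of $F$ does not enter.

**Lemma 5.** *Let $W,P,F$ be bounded self-adjoint operators on a separable Hilbert space, with $P\ge0$ compact and $\operatorname{rank}F\le N$. Let $T>0$ satisfy $T\|W\|\|P\|<1$, and put $\Sigma=\mathbb R\setminus(-T,T)$. Then on $\mathbb C\setminus\Sigma$,*
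$$f(g):=\det\big(I+g(I+gWP)^{-1}WF\big)=p(g)e^{h(g)},$$
*where $p$ is a polynomial of degree at most $4N$, $h$ is holomorphic, $h(0)=0$, and*
$$|h'(g)|\le \frac{16N}{\operatorname{dist}(g,\Sigma)}.$$

*Proof.* The nonzero spectrum of $WP$ is that of $P^{1/2}WP^{1/2}$, so $f$ is holomorphic off $\Sigma$.

First suppose that the dimension $n$ is finite, $W$ is invertible and $P>0$. Then $f=\det M_1/\det M_0$, where
$$M_0(g)=W^{-1}+gP,\qquad M_1(g)=W^{-1}+g(P+F).$$
Let $Z_i(J)$ count the zeros of $\det M_i$ in a set $J$. The polynomial $\det M_0$ has $n$ zeros, all in $\Sigma$. The polynomial $\det M_1$ is nonzero and has at most $n$ zeros.

As the real variable $t$ increases through a zero of order $k$ of $\det M_0$, the number of negative eigenvalues of $M_0(t)$ drops by exactly $k$. At a real zero of order $k$ of $\det M_1$, the corresponding number for $M_1(t)$ changes by at most $k$. The two numbers always differ by at most $N$. Therefore
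$$Z_1(J)\ge Z_0(J)-2N\quad\text{for every interval }J\subset\mathbb R.$$
Applied to the two components of $\Sigma$, this shows that $\det M_1$ has at most $4N$ zeros in $\mathbb C\setminus\Sigma$. Applied to the components of $\mathbb R\setminus J$, it shows that $|Z_1(J)-Z_0(J)|\le4N$.

Let $p(g)=\prod(1-g/g_j)$, the product being over the zeros off $\Sigma$, and write $f=pe^h$. Let $\xi$ be the distribution function of the signed measure $(Z_1-Z_0)|_\Sigma$, normalized to vanish on $(-T,T)$. Then $|\xi|\le4N$ and
$$h'(g)=\int\frac{d\xi(t)}{g-t}=-\int_\Sigma\frac{\xi(t)\,dt}{(g-t)^2}.$$
The bound follows from $\int_\Sigma|g-t|^{-2}dt\le4/\operatorname{dist}(g,\Sigma)$.

In general, compress the operators to an exhausting sequence of finite-dimensional subspaces containing $\operatorname{ran}F$. Perturb the compressions by amounts tending to zero, so that $W_n$ is invertible and $P_n>0$. Since $P$ is compact, $W_nP_n\to WP$ in norm, and $W_nF\to WF$ in trace norm. So $f_n\to f$ locally uniformly off $\Sigma$. The $h_n$ form a normal family. Along a subsequence $h_n\to h$, and $p_n=f_ne^{-h_n}$ converges to a polynomial of degree at most $4N$. ∎

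Write $\mathbb D_Y=\{g:|g-iY|\le1\}$. If $T,Y\ge2$, integrating the bound on $h'$ gives $|h|\le CN\log Y$ on $\mathbb D_0\cup\mathbb D_Y$. The maxima of $|p|$ on these two discs differ by a factor of at most $(Y+1)^{4N}$. Thus
$$\Big|\log\max_{\mathbb D_0}|f|-\log\max_{\mathbb D_Y}|f|\Big|\le CN\log Y.\tag{3.1}$$

## 4. Proof of Theorem 1(a) and Proposition 3

After translating, and changing the sign of $V$ if necessary, assume that $V\ge c_*>0$ on $B(0,2b)$, where $2b<a$. Let $\chi$ be the indicator function of $B(0,b)$. We work at $\lambda=i\sigma$ with $\sigma$ large.

### Step 1. Reduction to finite rank

Split $Q(i\sigma)=F+Q'$, where $F$ consists of the terms of (2.2) with $\ell\le C_1\sigma$. Then $F$ is self-adjoint, has rank $N=O(\sigma^{d-1})$, and $\|F\|\le e^{C\sigma}$. For $C_1\ge a$ large enough, (2.3) shows that $Q'$ has trace norm at most $e^{-\sigma}$. Put $P=R(i\sigma)+Q'$, so that $\|P\|\le2\sigma^{-2}$.

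We claim that $P\ge0$ if $C_1$ is large. In the channel $(\ell,j)$, the operator
$$R(i\sigma)-\frac{K_\nu(\sigma a)}{I_\nu(\sigma a)}\,e_{\ell j}\otimes e_{\ell j}$$
is the Dirichlet resolvent of $B$, which is positive. Also $K_\nu(x)\ge K_{1/2}(x)=\sqrt{\pi/(2x)}\,e^{-x}$ and $I_\nu(x)\le e^{3x-\nu}$. So $K_\nu(\sigma a)/I_\nu(\sigma a)\ge\pi$ for $\ell>C_1\sigma$, which proves the claim.

In $B$ we have
$$(-\Delta+\sigma^2)P=I,\qquad(-\Delta+\sigma^2)F=0.\tag{4.1}$$
Define
$$\tilde s(W)=\det\big(I+(I+WP)^{-1}WF\big).$$
By multiplicativity of determinants, uniformly for $W$ in bounded subsets of $L^\infty(B)$,
$$s_W(i\sigma)=\det\big(I+(I+WR(i\sigma))^{-1}WQ'\big)\,\tilde s(W)=(1+o(1))\,\tilde s(W).\tag{4.2}$$

### Step 2. A reference potential

We show that there is $z=z(\sigma)\in[\frac12,1]$ such that $V_0=z\chi$ satisfies
$$\log|\tilde s(V_0)|\ge c_1\sigma^d,\qquad c_1=c_1(d,b)>0.\tag{4.3}$$

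Put $\beta_\ell=\pi\int_0^bI_\nu(\sigma\rho)^2\rho\,d\rho$. For $x\ge4\nu\ge 4$ we have $I_\nu(x)\ge(x/2)^\nu/\Gamma(\nu+1)\ge2^\nu$. Hence
$$\beta_\ell\ge b^24^\nu\qquad\text{when } b\sigma/16\le\nu\le b\sigma/8.\tag{4.4}$$

By rotation invariance and the spectral theorem for $\chi P\chi$,
$$\tilde s(z\chi)=\prod_{\ell\le C_1\sigma}\big(1+\sin(\pi\nu)\,t_\ell(z)\big)^{m_\ell},\qquad t_\ell(z)=\int_{[0,1]}\frac{z\,d\omega_\ell(s)}{1+zs},$$
where $\omega_\ell$ is a positive measure of mass $\beta_\ell$. On $[\frac12,1]$ we have $t_\ell\ge\beta_\ell/4$ and $(\log t_\ell)'\ge\frac12$.

For $t>0$,
$$\log|1\pm t|\ge\log^+t+\log(1-e^{-|\log t|}),$$
and $u\mapsto\log(1-e^{-|u|})$ is integrable on $\mathbb R$. So the mean of $\log|\tilde s(z\chi)|$ over $[\frac12,1]$ is at least
$$\sum_{\ell\le C_1\sigma} m_\ell\log^+(\beta_\ell/4)-CN.$$
Together with (4.4), this proves (4.3).

### Step 3. At large imaginary coupling, $V_0$ is invisible

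Let $Y=\sigma^{2d+2}$. We claim that
$$|\tilde s(V_0+gV)-\tilde s(gV)|\le1\qquad(g\in\mathbb D_Y).\tag{4.5}$$

Let $W$ be either $W_0=gV$ or $W_1=V_0+gV$. Then $I+P^{1/2}WP^{1/2}=A+gA'$, with $A\ge I$ and $A'$ self-adjoint. Taking the imaginary part of $g^{-1}\langle(A+gA')u,u\rangle$ shows that the inverse has norm at most $|g|/\operatorname{Im}g\le2$. The identity $(I+XX')^{-1}=I-X(I+X'X)^{-1}X'$ then shows that $(I+WP)^{-1}$ and $(I+PW)^{-1}$ have norm $O(Y)$. Moreover,
$$(I+W_1P)^{-1}W_1F-(I+W_0P)^{-1}W_0F=(I+W_1P)^{-1}V_0\,(I+gPV)^{-1}F.\tag{4.6}$$

Let $u=(I+gPV)^{-1}F\varphi$ with $\|\varphi\|=1$. Then $\|u\|\le e^{C\sigma}$, and (4.1) gives $(-\Delta+\sigma^2+gV)u=0$ in $B$. Let $\psi$ be a real Lipschitz cutoff vanishing outside $B(0,2b)$. Multiply the equation by $\psi^2\bar u$, integrate, and add the real and imaginary parts. Since $\operatorname{Re}g+\operatorname{Im}g\ge Y-2$,
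$$\|\psi\nabla u\|^2+c_*(Y-2)\|\psi u\|^2\le2\sqrt2\,\|\psi\nabla u\|\,\|u\nabla\psi\|.$$
Hence $c_*(Y-2)\|\psi u\|^2\le2\|u\nabla\psi\|^2$.

Apply this to the balls $B_i=B(0,b+ib/J)$, $0\le i\le J$, with $J=\lfloor c\sqrt Y\rfloor$ and $c$ small. We obtain $\|u\|_{L^2(B_i)}\le e^{-1}\|u\|_{L^2(B_{i+1})}$, and so $\|\chi u\|\le e^{C\sigma-J}$. Thus the operator (4.6) has norm at most $e^{-c'\sigma^{d+1}}$.

After compression to $\operatorname{ran}F$, both determinants in (4.5) are determinants of $N\times N$ matrices of norm at most $e^{C\sigma}$. They therefore differ by at most $Ne^{CN\sigma-c'\sigma^{d+1}}$. Since $N\sigma=O(\sigma^d)$, this proves (4.5).

### Step 4. Return to bounded coupling

By (4.3), $I+V_0(P+F)$ is invertible. Define self-adjoint operators $\tilde P$ and $\tilde F$ by
$$\tilde P=P(I+V_0P)^{-1},\qquad \tilde P+\tilde F=(P+F)\big(I+V_0(P+F)\big)^{-1}.$$
Then $0\le\tilde P\le P$, because $V_0\ge0$. Also $\tilde F=(I+(P+F)V_0)^{-1}F(I+V_0P)^{-1}$ has rank $N$.

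Use the factorization
$$I+(V_0+gV)X=\big(I+gVX(I+V_0X)^{-1}\big)(I+V_0X)$$
with $X=P$ and with $X=P+F$. It gives
$$\tilde s(V_0+gV)=\tilde s(V_0)\det\big(I+g(I+gV\tilde P)^{-1}V\tilde F\big).$$
So (3.1) applies both to $\tilde s(V_0+gV)$ and to $\tilde s(gV)$, with error $CN\log Y=o(\sigma^d)$.

By (4.3) and (3.1), $\log\max_{\mathbb D_Y}|\tilde s(V_0+gV)|\ge(c_1-o(1))\sigma^d$. By (4.5), the same bound holds for $\tilde s(gV)$ on $\mathbb D_Y$. Applying (3.1) again,
$$\log\max_{|g|\le1}|\tilde s(gV)|\ge(c_1-o(1))\sigma^d.\tag{4.7}$$

### Step 5. The exceptional set

Lemma 5 with $T=\sigma$ gives $\tilde s(gV)=p(g)e^{h(g)}$, with $|h|\le16N$ on $|g|\le\sigma/2$. Let $E_\sigma$ be the union of the discs of radius $e^{-\sqrt\sigma}$ about the roots $g_i$ of $p$. Let $E$ be the set of points lying in $E_\sigma$ for infinitely many integers $\sigma$. Since $\sum_\sigma\sigma^{d-1}e^{-\alpha\sqrt\sigma}<\infty$ for every $\alpha>0$, the set $E$ has Hausdorff dimension zero.

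Fix $g\notin E$. For all large integers $\sigma$ and all $|g'|\le1$, we have $|g'-g_i|/|g-g_i|\le\sigma e^{\sqrt\sigma}$. There are at most $4N$ roots, so (4.7) and (4.2) give
$$\log|s_{gV}(i\sigma)|\ge(c_1-o(1))\sigma^d-O(N\sqrt\sigma)\ge\tfrac12c_1\sigma^d.$$
Lemma 4 yields $n_{gV}(4\sigma)\ge c(d,a,b)\,\sigma^d$. Since $n_{gV}$ is monotone, Theorem 1(a) follows. ∎

### Proof of Proposition 3

Choose $\epsilon=\pm1$ and $b,c_*>0$ with $\epsilon V\ge c_*\chi$. All the operators preserve parity. By (2.2), $\epsilon Q(i\sigma)\ge0$ on one of the two parity subspaces. For large $\sigma$,
$$\epsilon(I+VR(i\sigma))^{-1}V=|V|^{1/2}\big(I+\epsilon|V|^{1/2}R(i\sigma)|V|^{1/2}\big)^{-1}|V|^{1/2}\ge\tfrac12c_*\chi.$$
So the factor of $s_V(i\sigma)$ belonging to that subspace is at least $\prod(1+\frac12c_*\beta_\ell)^{m_\ell}$, the product being over $\ell$ of that parity. By (4.4), this is at least $e^{c\sigma^d}$. The proof of Lemma 4 applies unchanged to this factor, whose zeros are zeros of $s_V$. ∎

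## 5. Proof of Theorem 1(b)

Normalize $\|V\|_\infty=1$. Let $\mu_j(\lambda)$ be the eigenvalues of $VR(-\lambda)$, listed with algebraic multiplicity by decreasing modulus and padded with zeros. Put
$$w_n(\lambda)=\frac1n\sum_{j\le n}\log|\mu_j(\lambda)|,\qquad \Phi(r)=\max_{|\lambda|=r}\sum_j\log^+|\mu_j(\lambda)|.$$
Then $\Phi(r)\ge n\max_{|\lambda|=r}w_n$ for every $n$.

For large $r$, (2.1) shows that the sum defining $\Phi$ vanishes when $\operatorname{Im}\lambda\le0$. When $\operatorname{Im}\lambda>0$ and $|\lambda|=r$, the function $g\mapsto s_{gV}(\lambda)$ is holomorphic on $|g|\le c_0r$ and equals $1$ at $0$. Its zeros there are the points $-1/\mu_j(\lambda)$, with multiplicity. Jensen's formula and (2.4) give $\Phi(r)\le Cr^d$.

### Growth of eigenvalues

The logarithm of the spectral radius of a holomorphic operator function is subharmonic [Ve]. Applying this to $\bigwedge^nVR(-\lambda)$ shows that $w_n$ is subharmonic. By (2.1), $w_n+2\log t\le0$ on the line $\operatorname{Im}\lambda=-t$.

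Let $|\lambda_0|\le t/2$ and $\rho\ge4t$. In the domain $\{|\lambda|<\rho,\ \operatorname{Im}\lambda>-t\}$, the circular arc has harmonic measure $O(t/\rho)$ from $\lambda_0$. So whenever $w_n(\lambda_0)+2\log t>0$,
$$\max_{|\lambda|=\rho}w_n\ge \frac{c\rho}t\big(w_n(\lambda_0)+2\log t\big)-2\log t,\tag{5.1}$$
with $c>0$ absolute. We use this twice.

First, as $\alpha\to\infty$, the number of negative eigenvalues of $-\Delta\pm\alpha V$ is $\alpha^{d/2}\big(C_d\int V_\mp^{d/2}+o(1)\big)$, with $C_d>0$ [RS, §XIII.15]. By the Birman–Schwinger principle, $|\mu_n(0)|\ge c_Vn^{-2/d}$ for large $n$. Take $\lambda_0=0$ and $t=C_Vn^{1/d}$, so that the parenthesis in (5.1) is at least $1$. With $\rho=r$ and $n=\lfloor(c'r/\log r)^d\rfloor$, where $c'$ is small, the right side of (5.1) is at least $1$. Hence
$$c\,(r/\log r)^d\le\Phi(r)\le Cr^d.\tag{5.2}$$

Second, suppose that $|\lambda_0|=r$ and that $m\ge1$ eigenvalues at $\lambda_0$ have modulus at least $r^{-1/2}$. Take $n=m$, $t=2r$ and $\rho=Ar$, with $A$ a large absolute constant. The parenthesis in (5.1) is at least $\frac32\log r$, so the right side is at least $\log r$. Hence
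$$m\le\Phi(Ar)/\log r.\tag{5.3}$$

### Good scales

Call an integer $j$ *good* if $\Phi(A^{j+1})\le2A^d\Phi(A^j)$. By (5.2), every interval $[j-(d+1)\log_2j,\ j]$ with $j$ large contains a good integer.

For large good $j$, let $r=A^j$ and let $\lambda_j$ attain $\Phi(r)$. Let $\mu_1,\dots,\mu_m$ be the eigenvalues at $\lambda_j$ of modulus at least $r^{-1/2}$. By (5.3), $1\le m\le C\Phi(r)/j$.

Consider the function $s_{gV}(\lambda_j)/\prod_{i\le m}(1+g\mu_i)$. It is bounded by $e^{Cr^d}$ on $|g|=2\sqrt r$, has no zeros in $|g|\le\sqrt r$, and equals $1$ at $0$. By the Borel–Carathéodory inequality, its logarithm is $O_g(r^{d-1/2})$ for fixed $g$.

With $g_i=-1/\mu_i$, we have
$$\frac{|1+g\mu_i|}{\max(1,|\mu_i|)}=\frac{|g-g_i|}{\max(1,|g_i|)}\ge c_g\min(1,|g-g_i|).$$
Put $U_j(g)=\frac1m\sum_{i\le m}\log^+|g-g_i|^{-1}$. Then
$$\log|s_{gV}(\lambda_j)|\ge\Phi(r)-m\big(U_j(g)+C_g\big)-C_gr^{d-1/2}.\tag{5.4}$$

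### The exceptional set

Let $E$ be the Borel set of $g$ for which $U_j(g)>\sqrt j$ for infinitely many good $j$. Suppose that $E$ has positive dimension. By Frostman's lemma there are $\alpha>0$ and a probability measure $\tau$ on $E$ giving mass $O(\delta^{2\alpha})$ to every disc of radius $\delta$. By convexity,
$$\int e^{\alpha U_j}d\tau\le\frac1m\sum_i\int\max(1,|g-g_i|^{-\alpha})\,d\tau(g)\le C.$$
So $\tau(U_j>\sqrt j)\le Ce^{-\alpha\sqrt j}$. The Borel–Cantelli lemma gives $\tau(E)=0$, a contradiction. Thus $E$ has dimension zero.

For $g\notin E$ and large good $j$, (5.4) and (5.2) give
$$\log|s_{gV}(\lambda_j)|\ge\tfrac12\Phi(r)\ge cr^d(\log r)^{-d}.$$
By Lemma 4, $n_{gV}(4r)\ge cr^d(\log r)^{-d/\theta}$ at these radii. Consecutive good radii differ by a factor of at most $(\log r)^{C(d)}$, so (b) follows by monotonicity. ∎

## 6. Proof of Theorem 2

By scaling, take $a=1$, and write $V=v(|x|)$.

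### Step 1. Jost functions

With $\lambda=ik$, the radial equation in degree $\ell$ is
$$(\rho\partial_\rho)^2y=\big(\nu^2+\rho^2(k^2+v)\big)y.$$
Its regular solution is $\rho^\nu w(\rho)$, where
$$w(\rho)=1+\frac1{2\nu}\int_0^\rho\big(1-(t/\rho)^{2\nu}\big)(k^2+v(t))\,w(t)\,t\,dt.\tag{6.1}$$
The Jost function is the entire function
$$\mathcal F_\nu(k)=1+\int_0^1\frac{(k\rho/2)^\nu K_\nu(k\rho)}{\Gamma(\nu+1)}\,v(\rho)w(\rho)\,\rho\,d\rho .$$
Equivalently, $\mathcal F_\nu(k)=y'(1)K_\nu(k)-y(1)kK_\nu'(k)$, where $y=(k\rho/2)^\nu w/\Gamma(\nu+1)$. By the standard separation of variables (see [Z2]), the nonzero resonances are the points $ik\ne0$ with $\mathcal F_\nu(k)=0$. Each zero contributes $m_\ell$ times its order. Let $n_\nu(r)$ count the zeros of $\mathcal F_\nu$ in $|k|\le r$.

For $\nu>0$ we have $t(1-(t/\rho)^{2\nu})/(2\nu)\le t\log(\rho/t)\le\rho-t$. So (6.1) gives $|w|\le\exp(|k|+\|v\|_\infty^{1/2})$. For $\nu=n+\frac12$,
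$$\frac{(z/2)^\nu K_\nu(z)}{\Gamma(\nu+1)}=\frac{e^{-z}}{2\nu}\sum_{j=0}^n\frac{z^j}{j!}\prod_{0\le i<j}\frac{2n-2i}{2n-i}.$$
Consequently
$$|\mathcal F_\nu(k)-1|\le\frac{\|v\|_\infty}{2\nu}\exp\big(3|k|+\|v\|_\infty^{1/2}\big).\tag{6.2}$$

Functions $u$ of degree $\ell$ on $B$ satisfy $\ell\|u\|\le\|\nabla u\|$. So by (2.1), the degree $\ell$ part of $R(ik)$ has norm $O(1/\nu)$ for $\operatorname{Re}k\ge0$. By (2.3), the same holds on a whole disc $|k|\le c\nu$. Thus $\mathcal F_\nu$ has no zeros in that disc when $\nu$ is large. Together with (6.2) and Jensen's formula, this gives, for large $r$,
$$n_\nu(r)\le Cr\ \text{ for all }\nu,\qquad n_\nu(r)=0\ \text{ for }\nu\ge Cr.\tag{6.3}$$

Now fix $k$ with $\operatorname{Re}k>0$, and replace $v$ by $gv$ with $|g|\le c\nu$. The Jost function is holomorphic and zero-free in $g$, equals $1$ at $g=0$, and obeys (6.2) with $gv$ in place of $v$. The Borel–Carathéodory inequality at $g=1$ gives, for large $\nu$,
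$$\log|\mathcal F_\nu(\nu z)|=O(1+|z|)\qquad(\operatorname{Re}z>0).\tag{6.4}$$

### Step 2. A difference of Weyl functions

Put $\rho=e^{-x}$, $q(x)=e^{-2x}v(e^{-x})$ and $k=\nu z$. The radial equation becomes
$$-y''+\big(\nu^2(1+z^2e^{-2x})+q\big)y=0,\qquad x>0.$$
Let $z$ range over a compact subset of the connected domain $\Omega=\{z:1+z^2\notin(-\infty,0]\}$. Multiply the quadratic form of this equation by $\exp(-\frac i2\arg(1+z^2))$. For large $\nu$, its real part is then at least $c(\|y'\|^2+\nu^2\|y\|^2)$.

So there is a unique $H^1$ solution $y_q$ with $y_q(0)=1$. It is a multiple of the regular solution and is holomorphic in $z$. Testing the equation against $y_q-e^{-\nu x}$ gives $\|y_q\|_{L^2}^2\le C/\nu$. The same holds for the solution $y_0$ with $q=0$. Hence, locally uniformly in $\Omega$,
$$D(\nu,z):=y_0'(0)-y_q'(0)=\int_0^\infty q\,y_qy_0\,dx=O(1/\nu).\tag{6.5}$$

For $\operatorname{Re}z>0$ we have $y_0=I_\nu(k\rho)/I_\nu(k)$. So the logarithmic $\rho$-derivative of the regular solution at $\rho=1$ is $kI_\nu'/I_\nu+D$. Let $y$ be normalized as in Step 1. The Wronskian identity $k(I_\nu'K_\nu-I_\nu K_\nu')=1$ and the continuation formula for $K_\nu$ give
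$$\mathcal F_\nu(k)=y|_{\rho=1}\frac{1+DI_\nu K_\nu}{I_\nu},\qquad \mathcal F_\nu(-k)-\mathcal F_\nu(k)=\pi\sin(\pi\nu)\,y|_{\rho=1}\,I_\nu D,$$
with the Bessel functions evaluated at $k$. Thus
$$\frac{\mathcal F_\nu(-\nu z)}{\mathcal F_\nu(\nu z)}=1+\pi\sin(\pi\nu)\frac{D(\nu,z)\,I_\nu(\nu z)^2}{1+D(\nu,z)I_\nu(\nu z)K_\nu(\nu z)}.\tag{6.6}$$
We must show that oscillation of $v$ cannot make $D$ exponentially small.

### Step 3. No cancellation

We use the theorem of Levinson and Boas on which the argument of [R] rests ([Bo, p. 200]; see [R, Theorem 3.5 and Remark 3.6]):

> If $f$ is bounded and holomorphic in a closed right half-plane, and the real numbers $\nu_j\to+\infty$ are separated with $\sum1/\nu_j=\infty$, then
> $$\limsup_{j\to\infty}\frac{\log|f(\nu_j)|}{\nu_j}=\limsup_{\nu\to+\infty}\frac{\log|f(\nu)|}{\nu}.$$

**Lemma 6.** *There is a set $\mathcal G$ of density one among the positive half-integers such that $\nu^{-1}\log|D(\nu,\cdot)|\to0$ in $L^1_{\rm loc}(\Omega)$ as $\nu\to\infty$ in $\mathcal G$.*

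*Proof.* First take $z=0$ and allow $\nu$ to be complex. By (6.1), $w=1+O(1/|\nu|)$ uniformly in a half-plane $\operatorname{Re}\nu\ge C_0$. So
$$D(\nu,0)=\int_0^1v(\rho)\frac{w(\rho)}{w(1)}\rho^{2\nu+1}d\rho$$
is bounded and holomorphic there. With $w$ replaced by $1$, this is the Mellin transform used in [R].

Suppose that $|D(\nu,0)|\le e^{-\varepsilon\nu}$ on a set of half-integers with divergent reciprocal sum. Put $\delta=\varepsilon/4$. By the quoted theorem, $e^{2\delta\nu}D(\nu,0)$ is bounded on the real ray $[C_0,\infty)$. By the Phragmén–Lindelöf principle in the two quadrants, it is bounded in $\operatorname{Re}\nu\ge C_0$.

We show that this forces $q=0$ on $(0,\delta)$. This is a case of Simon's local uniqueness theorem [Si]. We give the short argument, modelled on Bennewitz [Be], since $q$ may be complex.

Let $\phi$ and $S$ solve $-y''+(\nu^2+q)y=0$ with Cauchy data $(1,-\nu)$ and $(0,1)$ at $x=0$. Then $\phi=y_q+DS$. For $0\le x\le\delta$ and $\operatorname{Re}\nu\ge C_0$, we have $|y_q|\le Ce^{-x\operatorname{Re}\nu}$ and $|S|\le Ce^{x\operatorname{Re}\nu}$. So $\psi=e^{\nu x}\phi$, which is entire in $\nu$, is bounded in that half-plane. The Volterra equation
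$$\psi(x)=1+\int_0^x\frac{e^{2\nu(x-t)}-1}{2\nu}\,q(t)\psi(t)\,dt$$
shows that $\psi$ is also bounded for $\operatorname{Re}\nu\le C_0$, and that it tends to $1$ as $\nu\to-\infty$. By Liouville's theorem, $\psi\equiv1$. Thus $\phi=e^{-\nu x}$ on $[0,\delta]$, and $q=0$ a.e. there. This contradicts the minimality of $a=1$.

So for each $\varepsilon>0$, the half-integers with $|D(\nu,0)|\le e^{-\varepsilon\nu}$ have density zero. A diagonal argument gives a set $\mathcal G$ of density one along which $\nu^{-1}\log|D(\nu,0)|\to0$.

By (6.5), the subharmonic functions $\nu^{-1}\log|D(\nu,\cdot)|$ are eventually nonpositive on each compact subset of $\Omega$. Along $\mathcal G$ they tend to $0$ at the origin. By the compactness theorem for subharmonic functions [H, Theorem 4.1.9], they are precompact in $L^1_{\rm loc}$, and every subharmonic limit $u$ satisfies $u\le0$ and $u(0)\ge0$. The maximum principle gives $u\equiv0$. ∎

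### Step 4. Counting

By Debye's asymptotics [O, Ch. 10], locally uniformly in $\operatorname{Re}z>0$,
$$\nu^{-1}\log|I_\nu(\nu z)|\to\operatorname{Re}\eta(z),\qquad I_\nu(\nu z)K_\nu(\nu z)=O(1/\nu).$$
Put $H_\nu(z)=\nu^{-1}\log|\mathcal F_\nu(-\nu z)|$. The set $\{\operatorname{Re}\eta=0\}$ has area zero. So (6.4), (6.6) and Lemma 6 show that, along $\mathcal G$, $H_\nu$ converges locally in measure to
$$H(z)=\begin{cases}2(\operatorname{Re}\eta(z))_+,&\operatorname{Re}z>0,\\0,&\operatorname{Re}z<0.\end{cases}$$

By (6.2), the $H_\nu$ are subharmonic and locally uniformly bounded above on $\mathbb C$. The convergence therefore holds in $L^1_{\rm loc}(\mathbb C)$, and the Riesz measures converge weakly. Let $M(t)$ be the mass of $\frac1{2\pi}\Delta H$ in $|z|\le t$. Then, along $\mathcal G$,
$$\nu^{-1}n_\nu(\nu t)\to M(t)$$
at every continuity point of $M$. By monotonicity, for each $\varepsilon>0$ the left side eventually lies between $M(t-\varepsilon)-\varepsilon$ and $M(t+\varepsilon)+\varepsilon$, uniformly for bounded $t$.

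Now $n_V(r)=\sum_\ell m_\ell n_\nu(r)+O(1)$. By (6.3), only $\nu\le Cr$ contribute. The indices outside $\mathcal G$ contribute $o(r^d)$, and those with $\nu\le\delta r$ contribute $O(\delta^{d-1}r^d)$. The remaining terms are squeezed between Riemann sums. Letting $r\to\infty$, then $\varepsilon\to0$, then $\delta\to0$, we obtain
$$\lim_{r\to\infty}\frac{n_V(r)}{r^d}=\frac2{(d-2)!}\int_0^\infty x^{d-1}M(1/x)\,dx=\frac2{(d-2)!}\int_0^\infty\frac{M(t)}{t^{d+1}}\,dt.$$

The function $H$ vanishes near $0$ and is $O(|z|)$. Jensen's formula gives $\int_0^tM(s)\,ds/s=\frac1{2\pi}\int_0^{2\pi}H(te^{i\vartheta})\,d\vartheta$. Integrating by parts,
$$\int_0^\infty\frac{M(t)}{t^{d+1}}\,dt=\frac d{2\pi}\int_{\mathbb C}\frac{H(z)}{|z|^{d+2}}\,dA(z).$$
The limit is therefore $c_d$. ∎
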